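\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}

\def\e{\varepsilon}
\def\R{\mathbb{R}}
\def\D{\mathcal{D}}
\def\Res{\mathcal{R}}
\def\Pol{\mathcal{P}}
\def\Op{\mathcal{O}}
\def\As{\mathcal{A}}
\def\x{\mathbf{x}}
\def\Div{\textup{div}\,}
\def\loc{\textup{loc}}
\def\ov{\overline}
\def\half{\frac{1}{2}}
\def\wtos{\stackrel{*}{\rightharpoonup}}

\begin{document}

\title{On the smoothing effect of the Total Variation flow\\ in dimension two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in dimension $N\ge 2$ the Total Variation flow is hypoelliptic: it
regularizes across its level sets, at the points where their mean curvature has a
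nonzero tangential gradient. Every solution which is uniformly close to a smooth
solution with this property is of class $C^\infty$. As a consequence, the
``staircasing effect'' of the one-dimensional flow does not extend to images. Near
such points of a $C^3$ image, an arbitrary noise of small amplitude $\sigma$ leaves
no jump and no plateau after a time of order $\sigma^{2/3}$. We also prove, for
$N\le 6$, that every Lipschitz solution is $C^\infty$ near almost every point at which
neither its gradient nor the tangential gradient of the mean curvature vanishes.
\end{abstract}

\section{Introduction}
We are concerned with the local regularity of the $L^2$-gradient flow of the functional
\[
J(u):=\int_A|Du|,\qquad A\subseteq\R^N,
\]
that is, of the solutions of
\begin{equation}\label{tv}
u_t=\Div\frac{Du}{|Du|}\,.
\end{equation}
The diffusion in \eqref{tv} acts only along the level sets of $u$, and one does not
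expect it to regularize across them. The existing theory agrees with this picture.
For $t>0$, bounded solutions are $BV$ in space and Lipschitz in time~\cite{ACM}. They
keep the modulus of continuity of the datum on convex domains~\cite{CCN} and create no
new jumps~\cite{CJN}, and there is a criterion for their continuity at a
point~\cite{DGK} (see \cite{GKL} for a survey). We know of no result in which a rough
solution becomes differentiable away from its plateaus.

In dimension one, Briani, Chambolle, Novaga and Orlandi~\cite{BCNO} proved that a
Wiener noise, however small, produces ``staircasing'' everywhere: almost surely,
$u(t)$ is locally constant on a dense open set (see also \cite{Ring,BoFi}). In higher
dimension, Jalalzai~\cite{Jal} treated the flow of radial data, and showed that the
minimizers of the related denoising problem are flat near their extrema. These results
leave open what the flow does to a general noisy image.

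We show that for $N\ge2$ the flow has a strong smoothing effect, which is invisible on
one-dimensional and radial solutions. To see the mechanism, let $N=2$ and write the level
line $\{u(t)=c\}$ as a graph $y=h(x,c,t)$, with curvature $H=-h_{xx}/(1+h_x^2)^{3/2}$.
Then \eqref{tv} reads $h_t+Hh_c=0$, and its linearization is
\[
\phi_t+H\phi_c=h_c\,\partial_x\big((1+h_x^2)^{-3/2}\phi_x\big).
\]
There is no diffusion in $c$. But if $H_x\ne0$ the transport term is a shear, and this
is a hypoelliptic equation of Kolmogorov type~\cite{Kol,Hor}. Since $H=u_t$, the
relevant condition in any dimension is
\begin{equation}\label{nd}
\nabla u\wedge\nabla u_t\ne0 .
\end{equation}
It says that $\nabla u\neq 0$ and that the mean curvature of the level set has a nonzero
tangential gradient. Equivalently, the normal to the level sets rotates in time.

Our main result, Theorem~\ref{thmain}, states that a solution which is uniformly close
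to a smooth solution satisfying \eqref{nd} is itself $C^\infty$. Nothing is assumed
on its gradient, which a priori could be a singular measure or vanish on a dense open
set. This is the main difficulty: the diffusion coefficient is $1/|Du|$, so that the
theory of kinetic equations with bounded measurable coefficients does not apply.

The proof follows the scheme of improvement of flatness, as in Savin's work on small
perturbation solutions~\cite{Savin}. We borrow from the theory of Prandtl's equation the
Crocco change of variables, which reveals a similar smoothing effect there~\cite{XZZ,JLY};
see also \cite{CPP} for another nonlinear equation whose hypoellipticity depends on the
solution. The use of Kolmogorov's fundamental solution to gain integrability for
subsolutions is due to Pascucci and Polidoro~\cite{PP} (see also \cite{GIMV}). The new
point is an estimate in $L^1$, in which the total variation across the level sets is
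balanced against the flux across them, which is quadratically small.

The paper is organized as follows. In Section~\ref{secflow} we recall the notion of
solution and rescale the equation. In Section~\ref{seclin} we show that small
perturbations converge uniformly to solutions of Kolmogorov's equation, and in
Section~\ref{secreg} we deduce Theorem~\ref{thmain}.

Section~\ref{secappl} contains two applications. The first one, Theorem~\ref{thnoise},
shows that the staircasing theorem of \cite{BCNO} fails in every dimension $N\ge2$. Near the
nondegenerate points of a $C^3$ image, the flow turns any noise of small amplitude, and
any sufficiently fine bounded noise, into a smooth function without critical points.
The second one, Theorem~\ref{thpartial}, needs no smallness assumption. If $N\le6$, a
Lipschitz solution is $C^\infty$ near almost every point at which \eqref{nd} holds in a
weak sense. In particular, a Lipschitz flow in the plane can have dense plateaus in a
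region only if almost all its level lines there are arcs of circles or segments.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Total Variation flow}\label{secflow}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Throughout, $N\ge2$ and $d=N-1$. The symbols $\nabla$, $D$ and $\Div$ refer to the space
variables, and inequalities between measurable functions are meant almost everywhere.

A \emph{solution} in an open set $\Op\subset\R^N\times\R$ is a function
$u\in L^\infty(\Op)$ such that $u_t\in L^2_\loc(\Op)$, $Du$ is a Radon measure, and
there is a vector field $z$ with
\[
|z|\le1,\qquad u_t=\Div z,\qquad (z,Du)=|Du|\quad\text{for a.e. }t .
\]
Here $(z,Dv):=\Div(vz)-v\,\Div z$. For $v\in BV\cap L^\infty$ this is a measure, with
$|(z,Dv)|\le|Dv|$ and absolutely continuous part $z\cdot\nabla v$, see~\cite{Anz}.
We say that $\x_0\in\Op$ is a \emph{regular point} of $u$ if $u$ is $C^\infty$ in a
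neighborhood of $\x_0$ and \eqref{nd} holds at $\x_0$. Regular points form an open set.

Let $A$ be $\R^N$ or a bounded Lipschitz open set, and $u_0\in L^2(A)\cap L^\infty(A)$.
By the \emph{flow} starting from $u_0$ we mean the gradient flow of $J$ in $L^2(A)$. It
is a solution in $A\times(0,\infty)$, with $z$ of zero normal trace, and it defines a
contraction semigroup in $L^2$ and in $L^\infty$ (see~\cite{ACM}). By homogeneity, its
right derivative satisfies
\begin{equation}\label{ut}
\|u_t(t)\|_\infty\le 2\|u_0\|_\infty/t .
\end{equation}
Each set $\{u(t)>c\}$ locally minimizes $E\mapsto \textup{Per}(E)+\int_Eu_t$. Hence it is
a $\Lambda$-minimizer of the perimeter in the sense of~\cite{Maggi}, with $\Lambda$ given
by~\eqref{ut}.

\subsection{Comparison with Lipschitz functions}
Let $W$ be a Lipschitz function and $\nu$ a Lipschitz vector field with $|\nu|\le1$ and
$\nabla W=|\nabla W|\nu$. We set
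\[
R_W:=W_t-\Div\nu,\qquad e:=1-z\cdot\nu\ \ge\ \tfrac12|z-\nu|^2 .
\]

\begin{lemma}\label{lemkato}
Let $u$ be a solution and $\beta\in C^{1,1}(\R)$ a convex function. Let $g=\beta'(u-W)$
and $\sigma=Dg+\beta''(u-W)\nabla W$. Then
\begin{equation}\label{kato}
\partial_t\beta(u-W)+\mu=\Div\big(g(z-\nu)\big)-gR_W,
\end{equation}
where
\[
\mu:=|\sigma|-\nu\cdot\sigma+\beta''(u-W)|\nabla W|\,e\ \ge\ 0 .
\]
\end{lemma}
\begin{proof}
Since $\partial_t\beta(u-W)=g\,\Div(z-\nu)-gR_W$, we have to check that
$\mu=(z,Dg)-\nu\cdot Dg$ for a.e.~$t$. We may assume $\beta''\le1$. Let $v=u-W$.
We have $\sigma=\beta''(v)\nabla u+D^sg$ and $\nabla u=|\nabla u|z$, so the absolutely
continuous parts agree. Both $g$ and $v-g$ are nondecreasing functions of $v$, whence
$|Dv|=|Dg|+|D(v-g)|$. The singular parts then satisfy
\[
|D^sv|=(z,Dv)^s=(z,Dg)^s+(z,D(v-g))^s\le|D^sg|+|D^s(v-g)|=|D^sv| .
\]
It follows that $(z,Dg)^s=|D^sg|$.
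\end{proof}

The choice $\beta(s)=s_+^2$ gives the comparison principle: if $R_W\ge0$ in a cylinder,
and $u\le W$ initially and near the lateral boundary, then $u\le W$.

\subsection{Rescaled formulation}\label{secresc}
We write $x=(x',y)\in\R^d\times\R$. A \emph{frame} at $\x_0=(x_0',y_0,t_0)$ consists of
a scale $r\in(0,1]$, two numbers $c,\kappa$, and a polynomial $q$ on $\R^d$ of degree at
most two with $q(0)=0$. It defines new variables and, for each function $W$, a rescaled
function:
\[
x'=x_0'+rX,\quad y=y_0+q(rX)+r^3Y,\quad t=t_0+r^2T,\qquad
\hat W=\frac{W-c-\kappa(t-t_0)}{r^3}.
\]
The Jacobian is constant. Whenever a frame is given, integrals $\iint$ and masses
$\|\cdot\|$ of functions and measures are normalized with respect to $dX\,dY\,dT$. We let
\[
Q=\{|X|<1,\ |Y|<1,\ |T|<1\},\qquad \delta_\eta(X,Y,T)=(\eta X,\eta^3Y,\eta^2T),\qquad
Q_\eta=\delta_\eta Q,
\]
and call \emph{cylinder} of the frame the set which corresponds to $Q$ in the original
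variables. The \emph{weighted degree} of a monomial is computed by giving the weights
$1,3,2$ to $X_i,Y,T$, and likewise to $x'_i,y,t$.

Let $W$ be smooth, with $v=\hat W$ and $v_Y>0$, and set
\[
p=\nabla q(rX)-r^2\frac{\nabla_Xv}{v_Y},\qquad
\D_i=\partial_{X_i}-\frac{v_{X_i}}{v_Y}\,\partial_Y,\qquad \tau_i=(e_i,p_i),\qquad 1\le i\le d.
\]
Then $\nabla W=v_Y(-p,1)$, the vectors $\tau_i$ are orthogonal to
$\nu=\nabla W/|\nabla W|$, and $\tau_i\cdot\nabla=r^{-1}\D_i$. Any vector
$\vartheta=(\vartheta',\vartheta_N)$ can be written as
$\sum_i\vartheta_i\tau_i+\sqrt{1+|p|^2}\,(\vartheta\cdot\nu)e_N$. Applying this to
$\vartheta=z-\nu$ we find, for any $\e>0$,
\begin{equation}\label{flux}
(z-\nu)\cdot\nabla=\e r\,\big(G\cdot\D-\e E\,\partial_Y\big),\qquad
G:=\frac{(z-\nu)'}{\e r^2},\quad E:=\frac{\sqrt{1+|p|^2}\;e}{\e^2r^4},
\end{equation}
and $|G|^2\le2E$.

Let $(a^{ij}(p))$ be the Hessian matrix of $\sqrt{1+|p|^2}$. We have
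$\Div\nu=-a^{ij}(p)\,r^{-1}\D_ip_j$, so that $R_W=r\Res[v]$, where
\begin{equation}\label{res}
\Res[v]:=v_T-a^{ij}(p)\,\D_i\Big(\frac{v_{X_j}}{v_Y}\Big)
+\frac{a^{ij}(p)-a^{ij}(p_0)}{r}\,q_{ij}+\frac{\kappa+a^{ij}(p_0)q_{ij}}{r}
\end{equation}
and $p_0=\nabla q(0)$. The last term is a constant. The other ones are smooth functions
of $r$, $q$, $X$ and the derivatives of $v$, up to $r=0$. At $r=0$ the third term is a
linear function of $X$ which does not depend on $v$.

We call \emph{model} a polynomial
\[
v^0=\alpha Y+P(X)+T\,b\cdot X,\qquad\alpha>0,\quad b\in\R^d\setminus\{0\},
\]
where $P$ is a homogeneous cubic. We will use two consequences of \eqref{res}. First,
\begin{equation}\label{affine}
\Res[v^0]=(\text{an affine function of }X)+O(r)\qquad\text{in }C^\infty_\loc .
\end{equation}
Second, if $r,\e\to0$, $q$ converges and $v\to v^0$ in $C^\infty$, then for any smooth $\psi$
\begin{equation}\label{lin}
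\Res[v+\e\psi]=\Res[v]+\e\big(L\psi+o(1)\big)\quad\text{in }C^\infty,\qquad
L:=\partial_T-B^{ij}\D_i\D_j .
\end{equation}
Here the $\D_i$ are the vector fields associated with $v^0$, and
\begin{equation}\label{defB}
B=\alpha^{-1}a(p_0),\qquad B^{-1}=\alpha\sqrt{1+|p_0|^2}\,(I+p_0\otimes p_0).
\end{equation}
For $v=v^0$ and $q$ fixed, the error $o(1)$ is $O(r+\e)$. The operator $L$ lowers the
weighted degree by two. In the coordinates $(X,\zeta,T)$, where $\zeta=v^0$, it reads
\begin{equation}\label{kolm}
L=\partial_T+b\cdot X\,\partial_\zeta-B^{ij}\partial_{X_i}\partial_{X_j}.
\end{equation}
A further linear change of variables turns it into Kolmogorov's operator
\[
\mathcal K=\partial_T+\xi_1\partial_\zeta-\Delta_\xi,\qquad(\xi,\zeta,T)\in\R^d\times\R\times\R .
\]
We recall that $\mathcal K$ is hypoelliptic, and that $\mathcal Kw\in H^s_\loc$ implies
$w\in H^s_\loc$ with the corresponding estimate~\cite{Hor}. Its fundamental solution~\cite{Kol} is
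\[
\Gamma=\Gamma_0\big(\xi-\xi',\ \zeta-\zeta'-(T-T')\xi_1',\ T-T'\big),
\]
where $\Gamma_0$ is smooth away from the origin and homogeneous of degree $-(d+3)$
under $\delta_\eta$. In particular, $w$ is continuous if $\mathcal Kw$ is bounded.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The linearized problem}\label{seclin}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
In this section we consider a sequence of frames with $r_j\to0$ and $q_j\to q$, positive
numbers $\e_j\to0$, functions $v_j$ converging in $C^\infty(\ov Q)$ to a model $v^0$, and
solutions $u_j$ in the corresponding cylinders. We assume that
\[
w_j:=\frac{\hat u_j-v_j}{\e_j}\quad\text{satisfies }|w_j|\le1\text{ in }Q,\qquad
\frac{\Res[v_j]}{\e_j}\to S\quad\text{uniformly in }Q .
\]

\begin{proposition}\label{proplin}
A subsequence of $(w_j)$ converges in $L^\infty_\loc(Q)$ to a solution of $Lw=-S$.
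\end{proposition}

We start with a lemma on kinetic inequalities. Fix $1<p_*<(d+5)/(d+4)$.

\begin{lemma}\label{lemkin}
For each ball $\mathcal B\subset\R^{d+2}$ there is a compact set
$\mathcal C\subset L^{p_*}(\R^{d+2})$, made of functions supported in a fixed ball, with
the following property. Let $0<\e\le1$, and let $\mathsf F,\mathsf G,\mathsf E,\mathsf S$
be integrable, supported in $\mathcal B$, and such that
\begin{gather*}
\partial_T\mathsf F+\xi_1\partial_\zeta\mathsf F\le\textup{div}_\xi\,\mathsf G+\e\,\partial_\zeta\mathsf E+\mathsf S,\\
\|\mathsf G\|+\|\mathsf E\|+\|\mathsf S\|+\|D_\xi\mathsf F\|+\e\|D_\zeta\mathsf F\|\le m .
\end{gather*}
Then for every $\lambda\in(0,1]$ there is $\mathsf F_\lambda\in(m/\lambda)\,\mathcal C$ with
$\|\mathsf F-\mathsf F_\lambda\|\le\lambda m$.
\end{lemma}
\begin{proof}
The difference $\mathsf M$ between the two sides of the differential inequality is a
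nonnegative measure with compact support, of mass $\int\mathsf S\le m$. Let the subscript
$\lambda$ denote the convolution, in the variable $\zeta$ only, with a standard mollifier
supported in $[-\lambda\e,\lambda\e]$. Then $\|\mathsf F-\mathsf F_\lambda\|\le\lambda m$, and
\[
\mathcal K\mathsf F_\lambda=\textup{div}_\xi(\mathsf G-D_\xi\mathsf F)_\lambda
+\big(\e\,\partial_\zeta\mathsf E_\lambda+\mathsf S_\lambda-\mathsf M_\lambda\big).
\]
The two measures in brackets have mass at most $Cm/\lambda$. Like $\mathsf F_\lambda$,
they are supported in a fixed closed ball $\mathcal B'$. Hence $\mathsf F_\lambda$ is obtained by
integrating the kernels $-\nabla_{\xi'}\Gamma$ and $\Gamma$ against them. These kernels
are Galilean translates of functions which are smooth away from the origin and
homogeneous of degrees $-(d+4)$ and $-(d+3)$. As $\delta_\eta$ has Jacobian $\eta^{d+5}$,
they belong to $L^{p_*}(\mathcal B')$, and they depend continuously in this space on the
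pole $(\xi',\zeta',T')\in\mathcal B'$. We take for $\mathcal C$ a multiple of the closed
symmetric convex hull of this compact family.
\end{proof}

\begin{lemma}\label{lemtrunc}
Let $\psi\in C^\infty(\ov Q)$ with $\psi\ge1$ near $\partial Q$. Then the sequence
$(w_j-\psi)_+$ is relatively compact in $L^1(Q)$, and for $j$ large
\begin{equation}\label{abp}
\sup_Q\,(w_j-\psi)_+\le C\,\|(w_j-\psi)_+\|^{\gamma/(1+\gamma)},
\end{equation}
where $\gamma=\half(1-1/p_*)$ and $C$ does not depend on $j$.
\end{lemma}
\begin{proof}
We drop the index $j$. Fix $s\ge0$, let $\omega=v+\e\psi$, and define $W$ by
$\hat W=\omega+\e s$. In this proof $\nu$, $p$, $\D$, $G$ and $E$ refer to $W$. The
quantities $|\nabla W|$, $1/|\nabla W|$, $|p|$ and $|\Div\nu|$ are bounded, and
$|R_W|\le C\e r$ by \eqref{lin}. Let
\[
f=(w-\psi-s)_+,\qquad \As=\{f>0\},\qquad m=|\As| .
\]
The function $f$ has compact support in $Q$, and $f\le C$. All constants are independent
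of $j$ and $s$.

\smallskip\noindent\emph{Step 1: energy estimate.}
We use Lemma~\ref{lemkato} with $\beta=\half(\cdot)_+^2$, so that $g=\e r^3f$ and
$\sigma=Dg+\chi_\As\nabla W$. Integrating \eqref{kato} we get
\begin{equation}\label{energy}
\|\mu\|\le C\e^2r^4m,\qquad\text{hence}\qquad\iint_\As|G|^2+E\le Cm .
\end{equation}
An integration by parts gives
\[
\|\sigma\|\le\|\mu\|+\iint\nu\cdot\sigma=\|\mu\|-\iint g\,\Div\nu+\iint_\As|\nabla W|\le Cm .
\]
Since $\tau_i\perp\nu$ and $|\sigma|-\nu\cdot\sigma\le\mu$, the Cauchy--Schwarz inequality yields
\[
\|\tau_i\cdot\sigma\|\le C\|\sigma\|^{1/2}\|\mu\|^{1/2}\le C\e r^2m .
\]
Now $\tau_i\cdot\sigma=\e r^2\D_if$ and $\e\,\partial_Yf=\sigma_N-\chi_\As W_y$. Therefore
\begin{equation}\label{bounds}
\|\D f\|+\e\|\partial_Yf\|+\iint_\As|G|+E\le Cm .
\end{equation}
Next we use \eqref{kato} with smooth convex functions $\beta$ which vanish on
$(-\infty,0]$ and whose derivatives increase to $\chi_{(0,\infty)}$. We drop $\mu$ and
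use \eqref{flux}. For every test function $\varphi\ge0$ we obtain
\begin{equation}\label{subsol}
-\iint f\varphi_T\le\iint_\As-G\cdot\D\varphi+\e E\varphi_Y+C\varphi .
\end{equation}

\noindent\emph{Step 2: Crocco variables.}
Assume, without loss of generality, that $b_1\ne0$. We introduce
\[
(\xi,\zeta,T)=\Psi(X,Y,T):=(\omega_T,X_2,\dots,X_d,\ \omega,\ T).
\]
As $j\to\infty$, $\Psi$ converges in $C^\infty(\ov Q)$ to
$(b\cdot X,X_2,\dots,X_d,v^0,T)$, which is a diffeomorphism of $\R^{d+2}$. Hence, for $j$
large, $\Psi$ is a diffeomorphism onto its image, and the derivatives of $\Psi$ and
$\Psi^{-1}$ are uniformly bounded. The vector fields transform as follows:
\[
\partial_T\ \mapsto\ \partial_T+\xi_1\partial_\zeta+\omega_{TT}\,\partial_{\xi_1},\qquad
\partial_Y\ \mapsto\ \omega_Y\partial_\zeta+\omega_{TY}\,\partial_{\xi_1}.
\]
Since $\D_i\omega=0$, the $\D_i$ are combinations of the $\partial_{\xi_l}$, and
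conversely, with bounded coefficients. Let $\mathsf F$ be the density of the image by $\Psi$ of
the measure $f\,dX\,dY\,dT$. By \eqref{bounds}, \eqref{subsol} and $\|f\|\le Cm$, the
function $\mathsf F$ satisfies the assumptions of Lemma~\ref{lemkin}, with $Cm$ in place of $m$.

\smallskip\noindent\emph{Step 3: conclusion.}
Take first $s=0$, and recall that $m\le|Q|$. For every $\lambda$, the functions
$\mathsf F$ lie within a distance $C\lambda$ of a compact subset of $L^1$ which does not
depend on $j$. They are thus relatively compact, and so are the functions $f$.

For general $s$, the function $\mathsf F$ vanishes outside a set of measure at most $Cm$.
By Lemma~\ref{lemkin} and H\"older's inequality,
\[
\|f\|\le C\lambda m+Cm^{2\gamma}\,m/\lambda .
\]
We choose $\lambda=(m/|Q|)^\gamma$ and get $\|f\|\le Cm^{1+\gamma}$. In other words,
$\Phi(s)=\|(w-\psi-s)_+\|$ satisfies $-\Phi'\ge C^{-1}\Phi^{1/(1+\gamma)}$ a.e. It follows
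that $\Phi$ vanishes for $s\ge C\Phi(0)^{\gamma/(1+\gamma)}$, which is~\eqref{abp}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proplin}]
Define $V_j$ by $\hat V_j=v_j$. From now on $\nu_j$, $e_j$, $G_j$, $E_j$ refer to $V_j$, and
\[
\mu_j=\e_j^{-2}r_j^{-4}\big(|Du_j|-\nu_j\cdot Du_j+|\nabla V_j|e_j\big).
\]
Given an open set $Q'\Subset Q$, we choose $\psi=-2$ on $Q'$ in Lemma~\ref{lemtrunc} and
in \eqref{energy} (with $s=0$). On $Q'$ we have $f=w_j+2\ge1$, and $W$ differs from $V_j$
by a constant. We deduce that $E_j$ is bounded in $L^1_\loc(Q)$ and, along a subsequence,
\[
w_j\to w\ \text{ in }L^2_\loc(Q),\qquad G_j\rightharpoonup G\ \text{ in }L^2_\loc(Q),\qquad
\mu_j\wtos\mu_\infty .
\]
We pass to the limit in \eqref{kato} with $W=V_j$, for $\beta(s)=s$ and $\beta(s)=s^2/2$.
By \eqref{flux}, and since the limit fields $\D_i$ are divergence free,
\begin{equation}\label{limeq}
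w_T=\D\cdot G-S,\qquad \partial_T\frac{w^2}{2}+\mu_\infty=\D\cdot(wG)-Sw .
\end{equation}

We now show that $G=B\D w$. We have $|\nabla V_j|\to\alpha\sqrt{1+|p_0|^2}$ uniformly. The
measures $|Du_j|$ converge weakly-$*$ to the same constant. Indeed,
$|Du_j|-\nu_j\cdot Du_j\to0$, and an integration by parts shows that
$\nu_j\cdot D(u_j-V_j)=O(\e_j)$ in the sense of distributions.

The fields $(z_j-\nu_j)/(\e_jr_j^2)$ are bounded in $L^2_\loc$. They differ from
$\sum_iG_{j,i}\tau_i$ by $\e_jr_j^2E_je_N$, which tends to zero in $L^1_\loc$. So they converge
weakly to $(G,p_0\cdot G)$. Recalling $e_j\ge\half|z_j-\nu_j|^2$ and \eqref{defB}, the last
term of $\mu_j$ contributes at least $\half B^{-1}G\cdot G$ to $\mu_\infty$. For the other
terms we use that, for $\vartheta\perp\nu_j$,
\[
|Du_j|-\nu_j\cdot Du_j\ \ge\ \vartheta\cdot Du_j-\tfrac12|\vartheta|^2|Du_j| .
\]
We take $\vartheta=\e_jr_j^2\sum_i\phi_i\tau_i$, with $\phi\in C_c^\infty(Q;\R^d)$, for which
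$\vartheta\cdot Du_j=\e_j^2r_j^4\,\phi\cdot\D w_j$. In the limit,
\[
\mu_\infty\ \ge\ \tfrac12B^{-1}G\cdot G+\phi\cdot\D w-\tfrac12B^{-1}\phi\cdot\phi .
\]
As $\phi$ is arbitrary, $\D w\in L^2_\loc(Q)$ and
\begin{equation}\label{lsc}
\mu_\infty\ \ge\ \tfrac12B^{-1}G\cdot G+\tfrac12B\D w\cdot\D w .
\end{equation}
In the coordinates of \eqref{kolm}, the first equation in \eqref{limeq} reads
$w_T+b\cdot X\,w_\zeta=\textup{div}_XG-S$, with $w\in L^\infty$ and
$\nabla_Xw,\,G\in L^2_\loc$. We mollify it and multiply by the mollification of $w$. By
Friedrichs' commutator lemma,
\[
\partial_T\frac{w^2}{2}+G\cdot\D w=\D\cdot(wG)-Sw
\]
in the variables $(X,Y,T)$. Comparing with \eqref{limeq} gives $\mu_\infty=G\cdot\D w$, and
then \eqref{lsc} forces $G=B\D w$. Hence $Lw=-S$, and in particular $w$ is continuous.

Finally, let $K\subset Q$ be compact and $\delta>0$. We choose a smooth $\psi\ge w$ with
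$\psi\le w+\delta$ on $K$ and $\psi\ge1$ near $\partial Q$. Then $\|(w_j-\psi)_+\|\to0$, and
\eqref{abp} gives $\limsup_j\sup_K(w_j-w)\le\delta$. The lower bound follows by applying
the same argument to the solutions $-u_j(x',-y,t)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Regularity of flat solutions}\label{secreg}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{theorem}\label{thmain}
Let $N\ge2$, let $U$ be a solution in $\Op$, and let $K\subset\Op$ be a compact set of
regular points of $U$. There is $\e>0$ such that, for every solution $u$ in $\Op$ with
\[
\|u-U\|_{L^\infty(\Op)}\le\e,
\]
all the points of $K$ are regular points of $u$. Moreover, as
$\|u-U\|_{L^\infty(\Op)}\to0$, all the derivatives of $u$ converge to those of $U$
uniformly on $K$.
\end{theorem}

We need some notation. Let $V$ be smooth near $\x_0$, with $V_y(\x_0)>0$. The frame
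\emph{adapted} to $V$ at $\x_0$, at the scale $r$, is defined by $c=V(\x_0)$,
$\kappa=V_t(\x_0)$, and by requiring that $y_0+q(x'-x_0')$ be the second order Taylor
polynomial of the level set of $V(\cdot,t_0)$ through $x_0$, written as a graph. The Taylor
expansion of $\hat V$ at the origin then starts with the terms of weighted degree three:
\[
\hat V=v^0+v^+,\qquad v^0=\alpha Y+P(X)+T\,b\cdot X .
\]
Here $v^0$ does not depend on $r$, and $\alpha=V_y(\x_0)$,
$b_i=\tau_i\cdot\nabla V_t(\x_0)$. Thus $v^0$ is a model exactly when $V$ satisfies
\eqref{nd} at $\x_0$. We denote by $|\cdot|$ the largest modulus of the coefficients of a
polynomial, and set
\[
[V]:=\max\{|q|,\ |v^0|,\ 1/\alpha,\ 1/|b|\}.
\]
Let $\Pol_k$ be the space of polynomials of weighted degree at most $k$. It is invariant
under the changes of variables given by the frames.

For each $k\ge3$ we fix an integer $\ell\ge k$ so large that, for the operators $L$
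associated with $[V]\le\Lambda$,
\begin{equation}\label{hypo}
\|w\|_{C^{k+3}(Q_{1/2})}\le C(k,\Lambda)\big(\|w\|_{L^\infty(Q)}+\|Lw\|_{C^{\ell-1}(Q)}\big).
\end{equation}
The constant is uniform because these operators are reduced to $\mathcal K$ by a compact
family of polynomial changes of variables. We say that $u$ is \emph{$(k,\e)$-flat} at
$\x_0$ with respect to $(V,r)$ if $V\in\Pol_k$, $u$ is a solution in the cylinder of the
adapted frame, and
\[
\|\hat u-\hat V\|_{L^\infty(Q)}\le\e,\qquad\|\Res[\hat V]\|_{C^\ell(Q)}\le\e .
\]

\begin{lemma}\label{lemimp}
Given $k\ge3$ and $\Lambda$, there are $\eta\in(0,1/8)$, $\delta>0$ and $C$ with the
following property. Assume that $u$ is $(k,\e)$-flat at $\x_0$ with respect to $(V,r)$,
that $[V]\le\Lambda$, and that $r,\e,|v^+|\le\delta$. Then $u$ is
$(k,\eta^{k-5/2}\e)$-flat at $\x_0$ with respect to some $(\tilde V,\eta r)$, and
\begin{equation}\label{drift}
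|\tilde q-q|+|\tilde v^0-v^0|\le C\e,\qquad|\tilde v^+|\le\eta|v^+|+C\e .
\end{equation}
\end{lemma}
\begin{proof}
The constants $C$ below depend only on $N$, $k$ and $\Lambda$, and $\eta$ will be chosen in
terms of them. If no $\delta$ is suitable, there is a sequence of counterexamples with
$r_j,\e_j,|v_j^+|\to0$. Let $v_j=\hat V_j$. Along a subsequence, $q_j$ converges, $v_j$
converges to a model, and $\Res[v_j]/\e_j\to S$ in $C^{\ell-1}(\ov Q)$. By
Proposition~\ref{proplin}, $w_j\to w$ locally uniformly, with $Lw=-S$.

Let $\pi$ be the part of weighted degree at most $k$ of the Taylor expansion of $w$ at the
origin. By \eqref{hypo},
\begin{equation}\label{taylor}
|\pi|\le C,\qquad|w-\pi|\le C\eta^{k+1}\ \text{ in }Q_{2\eta}.
\end{equation}
Moreover, the Taylor expansion of $S+L\pi=L(\pi-w)$ has no term of weighted degree
$\le k-2$. We define $\tilde V_j\in\Pol_k$ by prescribing that its rescaling in the old
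frame be $v_j+\e_j\pi$. By \eqref{lin}, the functions
\[
S_j:=\Res[v_j+\e_j\pi]/\e_j
\]
satisfy $\|S_j\|_{C^\ell(Q)}\le C$ for $j$ large, and converge to $S+L\pi$ in $C^{\ell-1}(\ov Q)$.

Let $Y=\theta_j(X)$ be the second order Taylor polynomial of the level set of
$(v_j+\e_j\pi)(\cdot,\cdot,0)$ through the origin. For $v_j$ this polynomial is zero, so
that $|\theta_j|\le C\e_j$. The frame adapted to $\tilde V_j$ has
$\tilde q_j=q_j+r_j^3\theta_j(\cdot/r_j)$. At the scale $\eta r_j$, the new variables are
mapped to the old ones by $\Theta_j\circ\delta_\eta$, where
$\Theta_j(X,Y,T)=(X,Y+\theta_j(X),T)$. The new rescaling of $\tilde V_j$ is
\[
\eta^{-3}\big((v_j+\e_j\pi)\circ\Theta_j-\e_j\pi(0)-\e_j\pi_T(0)T\big)\circ\delta_\eta .
\]
The polynomial in brackets has no term of weighted degree less than three, and differs
from $v_j$ by at most $C\e_j$. This gives \eqref{drift}.

In the new frame, the rescaling of $u_j-\tilde V_j$ and the residual of $\tilde V_j$ are
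\[
\e_j\eta^{-3}\,(w_j-\pi)\circ\Theta_j\circ\delta_\eta\qquad\text{and}\qquad
\e_j\eta^{-1}\,S_j\circ\Theta_j\circ\delta_\eta .
\]
By \eqref{taylor}, the first one is at most $\e_j(C\eta^{k-2}+o(1))$ in $Q$. The function
$S_j\circ\Theta_j$ is bounded by $C$ in $C^\ell(Q_{1/2})$, and its Taylor coefficients of
weighted degree $\le k-2$ tend to zero. By Taylor's formula, the second one is also at most
$\e_j(C\eta^{k-2}+o(1))$, in $C^\ell(Q)$. If $C\eta^{1/2}<1$, this is a contradiction for $j$ large.
\end{proof}

\begin{proposition}\label{propflat}
For every $\Lambda$ there is $\e_0>0$ with the following property. Let $V\in\Pol_3$ with
$[V]\le\Lambda$ at $\x_0$, and let $r\le\e_0$. Assume that, in the cylinder of the adapted
frame at the scale $r$, $u$ is a solution and
\begin{equation}\label{flat}
|u-V|\le\e_0r^3,\qquad|R_V|\le\e_0r .
\end{equation}
Then $\x_0$ is a regular point of $u$. In a neighborhood of $\x_0$ which depends only on
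$\Lambda$ and $r$, each derivative of $u$ is bounded in terms of its order, $\Lambda$, $r$
and $\|u\|_\infty$.
\end{proposition}
\begin{proof}
For $V\in\Pol_3$ we have $v^+=0$. By \eqref{affine}, the inequalities \eqref{flat} with any
$\e$ in place of $\e_0$ imply that $u$ is $(k,C_k(\e+r))$-flat, for every $k$.

We first iterate Lemma~\ref{lemimp} with $k=3$ and $2\Lambda$. At each step the flatness is
at least halved. By \eqref{drift}, if $\e_0$ is small the bound $[V]\le2\Lambda$ is
preserved. We get polynomials $V_i\in\Pol_3$ such that $u$ is $(3,\e_i)$-flat with respect
to $(V_i,r_i)$, where $r_i$ and $\e_i$ tend to zero geometrically.

Now let $k>3$. For $i$ large, depending only on $k$ and $\Lambda$, the number
$C_k(\e_i+r_i)$ is so small that we can iterate Lemma~\ref{lemimp} with $k$ and $3\Lambda$,
starting from $(V_i,r_i)$. Indeed, \eqref{drift} preserves both $[V]\le3\Lambda$ and
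$|v^+|\le\delta$. Along a geometric sequence of scales $\rho$, we obtain polynomials in
$\Pol_k$ which approximate $u$ within $C\rho^{k+1/2}$ in the cylinder of scale $\rho$. This
cylinder contains the Euclidean ball $B(\x_0,\rho^3/C)$. Hence, for all $s$ small,
\begin{equation}\label{camp}
\inf_{\deg\pi\le k}\|u-\pi\|_{L^\infty(B(\x_0,s))}\le Cs^{(k+1/2)/3},
\end{equation}
where $C$ and the range of $s$ depend only on $k$, $\Lambda$ and $r$.

If $\x$ is close to $\x_0$, then $[V]\le2\Lambda$ at $\x$, and the cylinder adapted to $V$ at
$\x$, at the scale $r/2$, is contained in the original one. So \eqref{flat} holds at $\x$
with $r/2$ and $8\e_0$. After reducing $\e_0$, we have \eqref{camp} for every $k$, uniformly
at all the points of a fixed neighborhood of $\x_0$. By Campanato's characterization of
H\"older spaces~\cite{Cam}, $u$ is $C^\infty$ there, with the stated bounds.

It remains to check \eqref{nd}. Since $u$ is smooth, its rescaling in the frame of
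$(V_i,r_i)$ is within $O(r_i)$ of its Taylor polynomial of weighted degree three. This
polynomial therefore differs from $v_i^0$ by $O(\e_i+r_i)$. Comparing the coefficients of $Y$,
$X$ and $TX$, we get at $\x_0$
\[
u_y=\alpha_i+o(1),\qquad\nabla_{x'}u+u_y\nabla q_i(0)=o(1),\qquad
\nabla_{x'}u_t+u_{ty}\nabla q_i(0)=b_i+o(1).
\]
As $\alpha_i$ and $|b_i|$ stay away from zero, \eqref{nd} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmain}]
Given $\x_0\in K$, we rotate the coordinates so that $\nabla U(\x_0)$ points along $e_N$. In
the frame adapted to $U$ we write $\hat U=v^0+v^+$, and define $V\in\Pol_3$ by $\hat V=v^0$.
Uniformly for $\x_0\in K$, we have $[V]\le\Lambda$ and $v^+=O(r)$ in $C^2(\ov Q)$. Since
$\Res[\hat U]=0$, we also have $\Res[v^0]=O(r)$. We fix $r$ so small that $U$ satisfies
\eqref{flat} with $\e_0/2$. Then Proposition~\ref{propflat} applies to $u$ as soon as
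$\|u-U\|_\infty\le\e_0r^3/2$. The convergence of the derivatives follows from the uniform
bounds, by interpolation.
\end{proof}

\begin{remark}\textup{
Condition \eqref{nd} cannot be replaced by $\nabla U\ne0$. For any bounded nondecreasing
$\phi$, the function $\phi(x_N)$ is a stationary solution, with $z=e_N$. Similarly, if
$\phi(s)-s$ is nondecreasing, then
\[
u(x,t)=\phi(|x|)+(N-1)\,t/|x|
\]
is a solution for $1<|x|<2$ and $0<t<1/(N-1)$, with $z=x/|x|$. In both cases all the
singularities of $\phi$ persist, however close $\phi$ is to a smooth function.}
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Applications}\label{secappl}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
In this section we consider flows in $A$, with data in $L^2(A)\cap L^\infty(A)$.

\subsection{Smoothing at small times}
We say that $u_0$ has a \emph{third order expansion} at $x_0\in A$ if, after a rigid motion
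sending $x_0$ to the origin,
\begin{equation}\label{exp}
\big|u_0-c-\alpha(y-q(x'))-P(x')\big|\le\varpi(\rho)\rho^3,\qquad
\rho:=\big(|x'|^6+|y-q(x')|^2\big)^{1/6},
\end{equation}
near the origin. Here $\alpha>0$, $q$ is as in Section~\ref{secresc}, $P$ is a homogeneous
cubic, and $\varpi$ is nondecreasing with $\varpi(0^+)=0$. Let $H=-a^{ij}(\nabla h)h_{ij}$ be
the mean curvature of the graph of $h=q-P/\alpha$. We set $\kappa=H(0)$ and $b=\nabla H(0)$.

\begin{proposition}\label{propinit}
Assume that $u_0$ has a third order expansion at $x_0$, with $b\ne0$. There are
$t_*,c_*>0$ such that, for $0<t<t_*$, the point $(x_0,t)$ is regular for every flow whose
datum $\tilde u_0$ satisfies $\|\tilde u_0-u_0\|_\infty\le c_*t^{3/2}$. The constants depend
only on upper bounds for $|q|$, $|P|$, $\alpha$, $1/\alpha$, $1/|b|$ and $\|u_0\|_\infty$, on
$\varpi$, and on the neighborhood in which \eqref{exp} holds.
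\end{proposition}
\begin{proof}
Let $u$ be the flow starting from $u_0$, and
\[
V=c+\alpha(y-q(x'))+P(x')+t(\kappa+b\cdot x') .
\]
In the frames $(r,c,\kappa,q)$ at the origin, $\hat V$ is a model $v^0$. At $t=0$, on the
graph of $h$, we have $R_V=O(|x'|^2)$. Hence the affine function in \eqref{affine} can be
taken to be zero, and $\Res[v^0]=O(r)$ on bounded sets.

We build a barrier. For $T\ge0$ and $M\ge1$, let
\[
\psi_0=\big(|X|^6+Y^2+(MT)^3\big)^{1/2},\qquad\psi=\psi_0+MT\,\psi_0^{1/3}.
\]
The function $\psi$ is homogeneous of degree three under $\delta_\eta$, and smooth away from
the origin. On $\{\psi_0=1\}$ we have $\psi_T\ge M$, while $|\D_i\D_j\psi|$ is bounded
independently of $M$. We fix $M$ such that $L\psi\ge1$ on this set, and let
\[
W=V+\e\,\psi(x',y-q(x'),t).
\]
Then $\hat W=v^0+\e\psi$ at every scale. Given a point with $\rho<\rho_0$ and
$0<Mt<\rho_0^2$, we choose the scale $r\le2\rho_0$ for which it lies on $\{\psi_0=1\}$. By \eqref{lin},
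\[
R_W/r\ \ge\ \e\big(1-C(r+\e)\big)-Cr
\]
at this point. This is positive if $\e$ is small and $\rho_0$ is small with respect to $\e$.
We also require $\varpi(2\rho_0)\le\e/2$, so that
\[
u_0\le\phi:=V(\cdot,0)+\tfrac\e2\rho^3\qquad\text{in }\{\rho<2\rho_0\}.
\]

To control $u$ near the lateral boundary, let $x_1\in\{\rho\le\rho_0\}$ and $s>0$. In a fixed
ball around $x_1$, we compare $u$ with
\[
\phi(x_1)+C\max\{|x-x_1|,s\}+Nt/s,\qquad\nu=\frac{x-x_1}{\max\{|x-x_1|,s\}},
\]
where $C$ is large, depending on $\rho_0$. Taking $s=\sqrt\tau$, we obtain
$u\le\phi+C'\sqrt\tau$ for $\rho\le\rho_0$ and $t\le\tau$. If $\tau$ is small, this gives
$u\le W$ for $\rho_0/2\le\rho\le\rho_0$ and $t\le\tau$. By comparison, and by the symmetric
argument from below,
\begin{equation}\label{trap}
|u-V|\le\e\,\psi(x',y-q(x'),t)\qquad\text{for }\rho<\rho_0,\quad0<t<\tau .
\end{equation}

Let now $t=2r^2$. The frame adapted to $V$ at $(0,t)$ has the same model $v^0$, and the
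polynomial $q-t\,b\cdot x'/\alpha$. Its cylinder at the scale $r$ is contained in
$\{\rho\le Cr\}\times(r^2,3r^2)$. For $r$ small, we have there $|u-V|\le C\e r^3$ and
$|R_V|\le Cr^2$, with $C$ independent of $\e$. We choose $\e$ such that $C\e\le\e_0/2$. As the
flow is a contraction in $L^\infty$, Proposition~\ref{propflat} applies whenever $r$ is small and
$\|\tilde u_0-u_0\|_\infty\le\e_0r^3/2$.
\end{proof}

\subsection{Noisy data}
\begin{theorem}\label{thnoise}
Let $N\ge2$, and let $\bar u_0$ be of class $C^3$ near a compact set $K\subset A$. Assume that on $K$
\begin{equation}\label{nd0}
\nabla\bar u_0\ne0,\qquad\nabla\bar u_0\wedge\nabla\Big(\Div\frac{\nabla\bar u_0}{|\nabla\bar u_0|}\Big)\ne0 .
\end{equation}
There are $t_*,c_*>0$ such that, for each $t\in(0,t_*)$, the flow $u$ starting from
$\bar u_0+n$ is $C^\infty$ in a neighborhood of $K\times\{t\}$, with $\nabla u\ne0$, in both of
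the following cases:
\begin{itemize}
\item[(i)] $\|n\|_\infty\le c_*t^{3/2}$;
\item[(ii)] $A$ is bounded and $n=n_j$, where $n_j\wtos0$ in $L^\infty(A)$ and $j$ is large enough.
\end{itemize}
\end{theorem}
\begin{proof}
Near a point of $K$, the level set of $\bar u_0$ through this point is the graph of a $C^3$
function $h$, and $\bar u_0-c=(\alpha+o(1))(y-h(x'))$. So \eqref{exp} holds uniformly on $K$,
and $|b|$ is bounded from below by \eqref{nd0}. Case (i) follows from
Proposition~\ref{propinit}. In particular, the points of $K\times(0,t_*)$ are regular for the
flow $\bar u$ starting from $\bar u_0$.

In case (ii), let $u_j$ be the flow starting from $\bar u_0+n_j$. We have
$J(u_j(t))\le\|u_j(0)\|_2^2/(2t)$. Along a subsequence, $u_j(t)\to\tilde u(t)$ in $L^2(A)$,
locally uniformly for $t>0$, and $\tilde u$ is a gradient flow of $J$ on $(0,\infty)$. Every
such flow satisfies $|\langle u_t,\varphi\rangle|\le J(\varphi)$. Applying this to $u_j$, we get
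$\tilde u(t)\rightharpoonup\bar u_0$ as $t\to0$. To see that this convergence is strong we
argue as in \cite{Bruck}. For $0<s<t$,
\[
|\langle\tilde u(s)-\tilde u(t),\tilde u(t)\rangle|\le(t-s)J(\tilde u(t))\le\int_s^tJ(\tilde u)
=\tfrac12\big(\|\tilde u(s)\|_2^2-\|\tilde u(t)\|_2^2\big).
\]
Hence $\|\tilde u(s)-\tilde u(t)\|_2^2\le2(\|\tilde u(s)\|_2^2-\|\tilde u(t)\|_2^2)$, and the
right-hand side tends to zero as $s,t\to0$. We conclude that $\tilde u=\bar u$, and that the
whole sequence converges.

By \eqref{ut}, for times bounded away from zero the superlevel sets of $u_j$ are
$\Lambda$-minimizers of the perimeter, with $\Lambda$ independent of $j$. They satisfy
uniform density estimates~\cite[Theorem~21.11]{Maggi}. Thus, if $u_j$ is larger (or smaller)
than a given value at a Lebesgue point, the same holds on a fixed fraction of each small ball
centered there. As $\bar u$ is continuous near $K\times\{t\}$, the convergence in $L^2$
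implies that $u_j\to\bar u$ uniformly near this set. We conclude by Theorem~\ref{thmain}.
\end{proof}

\begin{remark}\textup{
If $\bar u_0$ is real analytic and $A$ is connected, then \eqref{nd0} holds almost everywhere
as soon as it holds at one point. No structure is required of the noise in (i): it may be a
small multiple of a Brownian field, or be such that $\bar u_0+n$ is piecewise constant. Case
(ii) covers the usual model in which independent, centered and uniformly bounded random
variables, of fixed variance, are added on the pixels of a grid of mesh $1/j$. Indeed,
$n_j\wtos0$ almost surely, by Hoeffding's inequality and the Borel--Cantelli lemma.}
\end{remark}

\begin{remark}\textup{
Theorem~\ref{thnoise} concerns the flow, and says nothing about the minimizers of
$J(u)+\|u-u_0\|_2^2/(2t)$. The two coincide in dimension one~\cite{BCNO}, but not in
general~\cite{Jal}. It also does not exclude plateaus near the points where \eqref{nd0}
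fails, such as the extrema.}
\end{remark}

\subsection{Lipschitz solutions}
We finally consider flows which satisfy
\begin{equation}\label{lip}
|\nabla u|\le M\qquad\text{in }A\times(0,\infty),
\end{equation}
in the sense that each $u(t)$ is locally $M$-Lipschitz. This holds for instance when
$A=\R^N$ and $u_0$ is Lipschitz. For $N\le7$, the boundary $\Sigma_{t,c}$ in $A$ of the
$\Lambda$-minimizer $\{u(t)>c\}$ is a $C^1$ hypersurface~\cite[Theorems 26.5 and 28.1]{Maggi}.
We denote by $\nabla^\top$ the gradient along it.

\begin{theorem}\label{thpartial}
Let $2\le N\le6$, and let $u$ be a flow satisfying \eqref{lip}. For a.e.~$t$ and a.e.~$c$,
the mean curvature of $\Sigma_{t,c}$ is $u_t$ and belongs to $H^1(\Sigma_{t,c})$. For
a.e.~$t$, at a.e.~$x\in A$, one of the following holds:
\begin{itemize}
\item[(i)] $\nabla u(x,t)=0$;
\item[(ii)] $\nabla^\top u_t(x,t)=0$;
\item[(iii)] $u$ is $C^\infty$ in a neighborhood of $(x,t)$, and $\nabla u\ne0$ there.
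\end{itemize}
\end{theorem}
\begin{proof}
\emph{Step 1: the mean curvature.}
For $s>0$, let $u^s=u(\cdot,t+s)$, $z^s=z(\cdot,t+s)$ and $d_s=(u^s-u)/s$. Where
$\nabla u\ne0$, the vector $z$ is the unit normal to the level set, and
\[
(z^s-z)\cdot(\nabla u^s-\nabla u)\ \ge\ |\nabla u^s|-z\cdot\nabla u^s\ \ge\ \frac{|\nabla^\top u^s|^2}{2M}
=\frac{s^2|\nabla^\top d_s|^2}{2M}.
\]
The left-hand side is nonnegative everywhere, and its integral over $A$ is
$-\frac{d}{dt}\half\|u^s-u\|_2^2$. Hence, for $t_1>0$,
\[
\int_{t_1}^\infty\int_{\{\nabla u\ne0\}}|\nabla^\top d_s|^2\,dx\,dt\le M\|u_t(t_1)\|_2^2 .
\]
By Fatou's lemma, for a.e.~$t$ the inner integral is bounded along a sequence $s\to0$, while
$d_s\to u_t$ in $L^2(A)$. We fix such a time, and omit it from the notation. The coarea
formula and Fatou's lemma give $u_t\in H^1(\Sigma_c)$ for a.e.~$c$, and
\begin{equation}\label{h1}
\int_\R\int_{\Sigma_c}|\nabla^\top u_t|^2\,d\mathcal H^d\,dc<\infty .
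\end{equation}
For any smooth nondecreasing $\beta$, the function $\beta(u)$ locally minimizes
$v\mapsto\int|\nabla v|+u_tv$. As it is Lipschitz, we can differentiate this functional along
inner variations. By the coarea formula,
\[
\int_\R\beta'(c)\int_{\Sigma_c}\big(\textup{div}^\top\phi-u_t\,\phi\cdot z\big)\,d\mathcal H^d\,dc=0
\qquad\text{for all }\phi\in C_c^\infty(A;\R^N).
\]
Thus $u_t$ is the mean curvature of $\Sigma_c$ for a.e.~$c$.

\smallskip\noindent\emph{Step 2: level sets as graphs.}
Let $x_0$ be a point at which $u$ is differentiable, with $\nabla u(x_0)$ a positive multiple
of $e_N$. In a small ball around $x_0$, the sets $\{u>c\}$ with $c$ near $u(x_0)$ are close
to a half-space. By the regularity theorem for $\Lambda$-minimizers
\cite[Theorem~26.3]{Maggi}, there are a ball $B\subset\R^d$ and an open interval
$I\ni u(x_0)$ such that, for $c\in I$, these sets coincide near $x_0$, up to null sets, with the
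epigraphs of functions $h(\cdot,c)$ bounded in $C^{1,1/4}(B)$. We have $u(x',h(x',c))=c$, and $h$ is
increasing in $c$, with $D_ch\ge1/M$.

For a.e.~$c$, the function $h(\cdot,c)$ solves
\[
-a^{ij}(\nabla h)h_{ij}=k,\qquad k(x',c)=u_t(x',h(x',c)).
\]
By \eqref{ut} and \eqref{h1}, $k$ is bounded and $\nabla_{x'}k\in L^2(B\times I)$. After
shrinking $B$, the Calder\'on--Zygmund estimates bound $h(\cdot,c)$ uniformly in $W^{2,4}(B)$.
Applying them to difference quotients, and shrinking $B$ again, we get
$D_{x'}^3h\in L^2(B\times I)$.

\smallskip\noindent\emph{Step 3: expansion at almost every point.}
The translates of $\Pi_r=\{|x'|<r,\ |c|<r^3\}$ are the balls of a doubling metric, so that
Lebesgue's differentiation theorem holds for them. We apply it to $D^3_{x'}h$ and to the measure
$D_ch$. At a.e.~point of $B\times I$, which we move to the origin together with its image, there are
a homogeneous cubic $P_1$ and $\alpha\in(0,M]$ such that
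\[
h_r(X,Z):=r^{-3}h(rX,r^3Z)-P_1(X)-Z/\alpha
\]
satisfies
\[
\e_r:=\|D_X^3h_r\|_{L^2(\Pi_1)}+|D_Zh_r|(\Pi_1)\ \to\ 0\qquad\text{as }r\to0 .
\]
For $Z$ outside a set of measure $\e_r$, we have
$\|D^3_Xh_r(\cdot,Z)\|_{L^2}\le\sqrt{\e_r}$. Since $d\le5$, $H^3$ embeds in $L^\infty$, and
$h_r(\cdot,Z)$ is uniformly within $C\sqrt{\e_r}$ of a polynomial of degree at most two. By the
bound on $D_Zh_r$, these polynomials are within $C\sqrt{\e_r}$ of one another. As $h_r+Z/\alpha$
is monotone in $Z$, any one of them approximates $h_r$ within $C\sqrt{\e_r}$ on the whole of $\Pi_{1/2}$.

We come back to the original variables. The coefficients of degree $l\le2$ of the
polynomials obtained at two consecutive dyadic scales differ by $o(r^{3-l})$. Summing these
differences, we find a polynomial $q$ of degree at most two such that
\[
h(x',c)=q(x')+P_1(x')+c/\alpha+o\big(|x'|^3+|c|\big).
\]
By monotonicity we can invert this relation, and obtain \eqref{exp} with $P=-\alpha P_1$. At
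almost every point, the Taylor coefficients of the $H^3$ function $h(\cdot,c)$ are its weak
derivatives, so that $b=\nabla_{x'}k$.

By the coarea formula, what holds at the point $(x',h(x',c))$ for a.e.~$(x',c)$ holds at
a.e.~$x$ near $x_0$ with $\nabla u(x)\ne0$. Countably many such neighborhoods cover almost all of
$\{\nabla u\ne0\}$. Hence $u(t)$ has a third order expansion with $b\ne0$ at a.e.~$x$ where (i)
and (ii) fail.

\smallskip\noindent\emph{Step 4: conclusion.}
At such a point we apply Proposition~\ref{propinit} to the flow starting from $u(t)$. It shows
that $(x,s)$ is regular for all $s$ in some interval $(t,t+\tau)$. Let $\mathcal N$ be the set of
points $(x,t)$ which have this last property but are not regular. It is a Borel set, because the
regular set is open. For each $x$, the intervals attached to distinct times $t$ with
$(x,t)\in\mathcal N$ are disjoint, so there are at most countably many such times. By Fubini's
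theorem $\mathcal N$ is negligible, and the proof is complete.
\end{proof}

\begin{corollary}
Under the assumptions of Theorem~\ref{thpartial}, let $A'\subset A$ be open and let $I$ be an
interval of times. Assume that, for a.e.~$t\in I$, $u(t)$ is locally constant on a dense open
subset of $A'$. Then, for a.e.~$t\in I$ and a.e.~$c$, each connected component of
$\Sigma_{t,c}\cap A'$ has constant mean curvature. If $N=2$, it is contained in a circle or in a line.
\end{corollary}
\begin{proof}
Alternative (iii) cannot hold at an interior point of $A'\times I$. By the coarea formula, for
a.e.~$t\in I$ and a.e.~$c$ we then have $\nabla^\top u_t=0$ a.e.~on $\Sigma_{t,c}\cap A'$. Since
$u_t\in H^1(\Sigma_{t,c})$, it is locally constant there.
\end{proof}

\begin{remark}\textup{
Theorems~\ref{thmain} and~\ref{thnoise} hold in every dimension $N\ge2$, and for discontinuous
data. In Theorem~\ref{thpartial}, the bound \eqref{lip} is used to control the derivatives of the
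level sets, and the restriction $N\le6$ comes from the embedding of $H^3$ in $L^\infty$. We do not
know whether these two assumptions can be removed.}
\end{remark}

\end{document}
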